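\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cyc}{\mathsf{cyc}}
\newcommand{\Slice}{\mathsf{Slice}}
\newcommand{\rc}[1]{\|#1\|_{\mathrm{rc}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Matching Two Unknown Graphs with Almost Linearly Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study graph matching when the two graphs are arbitrary and can be read only through adjacency queries. Given two unknown $n$-vertex graphs, the task is to find a bijection whose number of disagreeing vertex pairs is within $\epsilon n^2$ of the minimum. Two samples of about $\sqrt n$ vertices contain a few correct seeds, but groups of similar vertices make wrong seeds look right. We overcome this by slicing the vertices according to their degrees in a similarity graph, and by counting witnesses of logarithmic depth within one slice. For every fixed $\epsilon>0$, our algorithm uses $n^{1+o(1)}$ queries. Hence the edit distance between two unknown graphs can be estimated, and isomorphism can be tested tolerantly, with $n^{1+o(1)}$ queries. The exponent is optimal. For ordinary isomorphism testing, the same method gives a non-adaptive tester with $O(n\log^{11/2}n)$ queries. This improves the $n\cdot 2^{O(\sqrt{\log n})}$ bound of Onak and Sun, and matches the $\Omega(n)$ lower bound of Fischer and Matsliah up to a polylogarithmic factor.
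\end{abstract}

\section{Introduction}

Graph matching asks for a bijection between two vertex sets that preserves as many adjacencies as possible. For correlated random graphs, much is known about when this can be done efficiently, with seeds \cite{MX} or without them \cite{MWXY}. For arbitrary dense graphs, an additive error of $\epsilon n^2$ is achievable in quasi-polynomial time \cite{AFK}.

We ask how much of the input must be read, in the adjacency-query model of property testing \cite{GGR}. The basic problem is to distinguish isomorphic graphs from graphs that disagree on $\epsilon n^2$ pairs under every bijection. Fischer and Matsliah \cite{FM} considered four settings, with one or two unknown graphs and with one-sided or two-sided error. They settled three of them up to logarithmic factors. For two unknown graphs and two-sided error, they left a gap between $\Omega(n)$ and $\tilde O(n^{5/4})$. Onak and Sun \cite{OS} lowered the upper bound to $n\cdot2^{O(\sqrt{\log n})}$, which is the best bound we know of.

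These testers need not accept graphs that are merely close to isomorphic, whereas graph matching is mostly concerned with noisy copies. Chakraborty, Ghosh, Mishra and Sen \cite{CGMS} showed that the tolerant problem has query complexity $\tilde\Theta(n)$ when one graph is fully known. For two unknown graphs we are not aware of any near-linear bound. The natural approach samples $\tilde\Theta(\sqrt n)$ vertices from each graph, so that the samples share a few correct seeds, and then reads all of their rows. This costs $\tilde\Theta(n^{3/2})$ queries.

Our approach has parallels with the work of Yu, Xu and Lin \cite{YXL}, who showed that polylogarithmically many seeds suffice to match correlated power-law graphs. They look for witnesses $D$ hops away, so that a few seeds go a long way. To keep fake pairs from collecting witnesses as well, they work in one degree slice and discard the vertices of higher degree. The first matches then start a cascade. We use loose analogues of their witnesses and degree slices for arbitrary graphs. Hop distance is uninformative in a dense graph, so our witnesses are $D$-tuples of seeds, and our degrees count vertices with similar rows.

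\begin{theorem}[Summary of main results]
Fix $\epsilon>0$. For any two unknown $n$-vertex graphs, $n^{1+o(1)}$ queries suffice to find a bijection that is optimal up to $\epsilon n^2$ disagreements. Moreover, $O(n\log^{11/2}n)$ non-adaptive queries suffice to test isomorphism.
\end{theorem}

The main difficulty is that there are superpolynomially many guesses for the seeds, and we must reject the wrong ones without reading their rows. A wrong guess can produce many apparent matches that all come from a small part of the graphs. We show that this can be excluded by a test on pairs of vertices \emph{within} each graph, because witness counts form a positive semidefinite kernel. For noisy graphs the test certifies only a weak correlation, which we then amplify.

Several ingredients are borrowed. Guessing seeds inside two samples and labeling vertices by their adjacency to the seeds come from \cite{FM}. Estimating row distances within each graph, and looking for collisions between the samples, come from \cite{OS}. Bounding cross terms of a kernel by within-sample terms is familiar from two-sample testing \cite{GBRSS}, and the tester uses Sinkhorn scaling \cite{Sink}. Our slicing is an energy-decrement argument in the style of \cite{FK,AFKS}. The amplification is maximum-entropy learning of a density matrix, as in \cite{ACHKN}. Lemma~\ref{lem:round} is a known comparison of fractional and integral edit distance \cite{Pik}, which we reprove for completeness.

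\section{Model}

Let $G_1,G_2$ be graphs on known vertex sets $V_1,V_2$ of size $n$. We encode them as symmetric $\pm1$ matrices with diagonal $-1$. A query reveals one entry. For a bijection $\pi:V_1\to V_2$, let
\[
\err(\pi)=n^{-2}\,\big|\{(x,z):G_1(x,z)\ne G_2(\pi x,\pi z)\}\big|,\qquad \dist=\min_\pi\err(\pi).
\]
We count queries only. Our algorithms do not run in polynomial time.

\paragraph*{Notation}
For a square matrix $M$, let $\rc M$ be its largest absolute row or column sum. This norm is submultiplicative and dominates the spectral norm. If $\rc M\le1$, then $M$ is the mean of a random signed permutation matrix (Appendix~\ref{app:support}). We write $\|M\|_1$ for the sum of the absolute entries, and we identify a bijection with its matrix.

An \emph{array} is a matrix whose entries are vectors of norm at most $1$ in a Euclidean space. For arrays $A$ on $V_1^2$ and $B$ on $V_2^2$, and matrices $\sigma,\tau$ on $V_1\times V_2$, put
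\[
\val_{A,B}(\sigma,\tau)=n^{-2}\sum_{x,y,z,w}\sigma(x,y)\,\tau(z,w)\,\ip{A(x,z)}{B(y,w)}.
\]
Thus $\val_{G_1,G_2}(\pi,\pi)=1-2\,\err(\pi)$.

A \emph{seed} is any triple $(s,t,\chi)\in V_1\times V_2\times\{\pm1\}$. For $\rc\tau\le1$, a \emph{$\tau$-seed} is obtained by drawing a signed permutation matrix with mean $\tau$ and taking the position and sign of a uniformly random nonzero entry. Then $s$ and $t$ are each uniform, and $\E[\chi\mathbf 1\{(s,t)=(z,w)\}]=\tau(z,w)/n$.

``With high probability'' (w.h.p.) means with probability $1-n^{-\omega(1)}$. We omit rounding where it is immaterial.

\section{Key Algorithmic Ideas}

First, we use deep witnesses. Call a $D$-tuple of seeds a witness for $(x,y)$ if $x$ and $y$ have the same adjacency to each of its members. The fraction of witnesses is a $D$-th power of a similarity. With $D=\Theta(\log n)$, all the unrelated vertices together contribute almost nothing. These powers form a positive semidefinite matrix on $V_1\cup V_2$, so many cross-graph witnesses force many within-graph witnesses. Within one graph we know what to expect, since a few random columns reveal all row similarities approximately.

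Second, we control degrees. A vertex similar to many others acts as a hub and creates many fake pairs. If the graphs are isomorphic, it suffices to reweight the vertices so that all degrees are equal. If they are not, a row may share one component with many rows and another with only its true partner. We therefore split the \emph{rows} into components of different degrees. We keep one slice and subtract the components of higher degree.

Third, we cascade. One slice yields a correspondence that explains only a little of the correlation between the graphs. We record it in a predictor and repeat the search on the unexplained part. An entropy bound limits the number of repetitions.

\section{The Sliced-Witness Algorithm}

\subsection{Algorithm description}

\paragraph{Trials.}
A \emph{kernel} is a positive semidefinite matrix $K$ on $V_1\sqcup V_2$ with entries in $[0,1]$. We denote its $V_1\times V_2$ block by $\omega$. An \emph{envelope} for $K$ is a symmetric nonnegative matrix $E$ on same-side pairs, with row sums at most $1$ and with $E(x,x)\ge K(x,x)$. A same-side pair is \emph{bad} if $K(x,x')>E(x,x')$.

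A \emph{trial of rate} $\gamma\in[1/n,1]$ samples every vertex independently with probability $p=\sqrt{\gamma/n}$. It draws independent uniform variables $U_{xy}\in[0,1]$, and \emph{marks} a sampled pair $(x,y)\in V_1\times V_2$ if $U_{xy}<\omega(x,y)$. The trial \emph{alarms} if it samples a bad pair. It \emph{returns} $(x,y)$ if this is the only marked pair. Put
\[
\nu(x,y)=\gamma^{-1}\,\Prob\{\text{the trial returns }(x,y)\}.
\]
The same sample and the same $U_{xy}$ can be used to run a trial for many kernels at once.

\paragraph{Peeling.}
For a family of vectors $r=(r_x)$ indexed by one side, let $\|r\|^2=\frac1n\sum_x\|r_x\|^2$. An \emph{$h$-averaging} is specified by disjoint sets (\emph{cells}) of size at least $h$ and by signs $\varsigma_x$. It is the matrix with $P(x,x')=\varsigma_x\varsigma_{x'}/|I|$ when $x,x'$ lie in the same cell $I$, and with zeros elsewhere. It is an orthogonal projection, and $\rc P\le1$. Define
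\[
\|r\|_{(h)}=\max\{\|Pr\|: P\text{ an $h$-averaging}\}.
\]
This seminorm is invariant under signed permutations of the indices. By convexity,
\begin{equation}\label{eq:mono}
\|Mr\|_{(h)}\le\rc M\,\|r\|_{(h)}.
\end{equation}
To \emph{peel $r$ at $(h,\theta)$}, repeat the following while $\|r\|_{(h)}>\theta$: choose a maximizing $P$, record the \emph{piece} $Pr$, and replace $r$ by $r-Pr$. Each step lowers $\|r\|^2$ by more than $\theta^2$. So if $\|r\|\le1$, there are at most $\theta^{-2}$ pieces.

\paragraph{Slices.}
Fix an integer $k\ge1000$, and set
\[
\Lambda=n^{1/k},\qquad h_j=n/\Lambda^j,\qquad m=\lceil\ln^2n\rceil .
\]
Given $\epsilon\in(0,1)$, let $\theta_k=\epsilon/4$, and for $j=k,\dots,1$ define the constants
\[
\epsilon_j=\frac{\epsilon\theta_j^2}{2k},\qquad c_j=\frac{\epsilon_j^5}{2^{17}},\qquad \theta_j'=\frac{c_j^{k+1}}2,\qquad \theta_{j-1}=2^{-\theta_j^{-2}}\,\frac{\epsilon_j(\theta_j')^2}{8}.
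\]
Let $L=2^{\sum_{j=1}^k(\theta_j^{-2}+(\theta_j')^{-2})}$ and $\epsilon'=\min_jc_j^2/L^2$. The procedure $\Slice(A,B,\epsilon)$ is as follows.

\begin{enumerate}
\item[(S1)] Query $m$ independent uniform columns of each array. Let $\hat a_x$ and $\hat b_y$ be the observed parts of the rows, multiplied by $m^{-1/2}$.
\item[(S2)] Peel $\hat a$ successively at $(h_1,\theta_1),\dots,(h_k,\theta_k)$. Every piece $g$ gives one slice through the steps below. If $g$ was found at level $j$, write $c=c_j$ and $h=h_j$.
\item[(S3)] If $j\ge2$, let $g'$ be what remains of $\hat b$ after peeling it at $(h_{j-1},\theta_j')$. If $j=1$, let $g'=\hat b$. Set to zero the vectors of $g$ with norm above $8/\epsilon_j$, and the vectors of $g'$ with norm above $64/\epsilon_j^2$. Multiply both families by $\epsilon_j^2/128$. All vectors now have norm at most $1/2$.
\item[(S4)] Call two same-side vertices \emph{neighbors} if their vectors have inner product at least $c^k/2$ in absolute value. If $j\ge2$, then as long as some vertex has at least $h_{j-1}$ neighbors, set the vectors of all these neighbors to zero. Let $\mathcal N$ be the final neighbor relation together with the diagonal. Its degrees are at most $h\Lambda+1$.
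\item[(S5)] We now have $g=\alpha_0\hat a$ and $g'=\beta_0\hat b$, for known matrices with $\rc{\alpha_0},\rc{\beta_0}\le L$. Let $\alpha$ be the average of $m$ independent signed permutation matrices with mean $\alpha_0/L$. Define $\beta$ from $\beta_0$ in the same way.
\item[(S6)] For a sequence $S=(s_i,t_i,\chi_i)_{i\le m}$ of seeds, define
\[
F_x=\tfrac L{\sqrt m}\big((\alpha A)(x,s_i)\big)_{i\le m}\quad(x\in V_1),\qquad
F_y=\tfrac L{\sqrt m}\big(\chi_i\,(\beta B)(y,t_i)\big)_{i\le m}\quad(y\in V_2),
\]
and shrink any of these vectors that is longer than $1$ to length $1$. Let $D$ be the least even integer with $c^{kD}\le n^{-2}$. Set
\[
K_S(x,y)=\frac{\ip{F_x}{F_y}^D}{3h\Lambda}\quad(x,y\in V_1\sqcup V_2),\qquad E=\frac{\mathbf 1_{\mathcal N}+n^{-2}}{3h\Lambda}.
\]
\end{enumerate}
The slice is $(\alpha,\beta,E,(K_S)_S)$. By the Schur product theorem each $K_S$ is a kernel, and $E$ is an envelope for it. The number of slices is bounded in terms of $\epsilon$ and $k$.

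\paragraph{The matching algorithm.}
Algorithm~\ref{alg:weak} applies slicing to the rows and then to the columns. For a pair of slices, and for $e=(x,y)$ and $f=(z,w)$, it uses
\[
R(e,f)=\big\langle(\alpha A\alpha'^\top)(x,z),\,(\beta B\beta'^\top)(y,w)\big\rangle\in[-1,1].
\]

\begin{algorithm}[h]
\caption{Weak matching of arrays $A,B$ with parameter $\epsilon$.}\label{alg:weak}
\begin{algorithmic}[1]
\STATE For each slice $(\alpha,\beta,E,K)$ of $\Slice(A,B,\epsilon)$, run $\Slice((\alpha A)^\top,(\beta B)^\top,\epsilon')$. For each resulting slice $(\alpha',\beta',E',K')$, perform lines 2--5.
\STATE Form a \emph{pool} as the union of $m$ independent samples, each keeping every vertex with probability $\ln n/\sqrt n$. A \emph{candidate} is a pair $(S,S')$ of sequences of $m$ seeds with vertices in the pool.
\STATE Run $\Lambda^{181}$ independent quadruples of trials of rate $\gamma=\Lambda^{-18}$. For each candidate, two trials of a quadruple use $K_S$ and two use $K'_{S'}$. If they return $e,e'$ and $f,f'$, the score is $R(e,f)R(e,f')R(e',f)R(e',f')$. Otherwise it is $0$.
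\STATE A candidate \emph{passes} if it has no alarm and its average score is at least $2\gamma^4\Lambda^{-18}$. If none passes, skip to the next pair of slices. Otherwise fix one, read the columns of its seeds, and compute the matrices $\nu,\nu'$ of $K_S,K'_{S'}$. With $\eta=\Lambda^{-40}$, set to zero their rows and columns of sum above $1/(\eta n)$, obtaining $\mu,\mu'$.
\STATE Repeat $\Lambda^{100}$ times: draw $e'$ and $f'$ with probabilities proportional to $\mu$ and $\mu'$, compute
$\sigma_{f'}(e)=\eta n\,\mu(e)R(e,f')$ and $\tau_{e'}(f)=\eta n\,\mu'(f)R(e',f)$,
and output $(\alpha^\top\sigma_{f'}\beta,\ \alpha'^\top\tau_{e'}\beta')$.
\end{algorithmic}
\end{algorithm}

Every output matrix has $\rc\cdot\le1$. Algorithm~\ref{alg:main} amplifies these outputs. A \emph{predictor} is a positive semidefinite matrix $X$ on $V_1^2\sqcup V_2^2$ with unit diagonal. It is the Gram matrix of the entries of two arrays $\tilde G_1,\tilde G_2$, and we write $\val_X=\val_{\tilde G_1,\tilde G_2}$. Its entropy is $-\operatorname{tr}(\rho\ln\rho)$, where $\rho=X/(2n^2)$.

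\begin{algorithm}[h]
\caption{The Sliced-Witness algorithm.}\label{alg:main}
\begin{algorithmic}[1]
\STATE Let $\xi=\Lambda^{-100}$, and let $\mathcal C_1$ be the set of all predictors.
\FOR{$t=1$ to $\Lambda^{201}$}
\STATE Let $X_t\in\mathcal C_t$ have maximum entropy, with arrays $\tilde G_1,\tilde G_2$. (If $\mathcal C_t$ is empty, fail.) Let $\pi_t$ be a bijection maximizing $\val_{X_t}(\pi,\pi)$.
\STATE Run Algorithm~\ref{alg:weak} with parameter $\epsilon/4$ on $A=(G_1,\tilde G_1)/\sqrt2$ and $B=(G_2,-\tilde G_2)/\sqrt2$.
\STATE For each of its outputs $(\sigma,\tau)$, and for $(\pi_t,\pi_t)$, estimate $\val_{G_1,G_2}(\sigma,\tau)$ from $\Lambda^{201}$ samples. Obtain $\mathcal C_{t+1}$ from $\mathcal C_t$ by requiring $\val_X(\sigma,\tau)$ to be within $\xi$ of each estimate.
\ENDFOR
\STATE Output the $\pi_t$ with the largest estimate $\hat v$, and the number $(1-\hat v)/2$.
\end{algorithmic}
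\end{algorithm}

A sample in line 5 is $\chi\chi'G_1(s,s')G_2(t,t')$, for an independent $\sigma$-seed $(s,t,\chi)$ and $\tau$-seed $(s',t',\chi')$.

\paragraph{The isomorphism tester.}
Here slicing is replaced by reweighting. Let $\eta=c_0\epsilon^2$ for a small absolute constant $c_0$, and set
\[
D=\frac{2\ln n}{\eta},\qquad \delta=\frac{\eta}{2D},\qquad \ell=\Big\lceil\frac{2\ln n}{\delta^2}\Big\rceil,\qquad N=\Big\lceil\frac{(2\ell+2)\ln n}{\eta^6}\Big\rceil .
\]
If $2\ell>n$, read both graphs completely. Otherwise run Algorithm~\ref{alg:test}.

For same-side vertices, let $d(x,x')$ be the fraction of columns in which their rows differ. For $S=(s_i,t_i)_{i\le\ell}$, label $x\in V_1$ by $(G_1(x,s_i))_i$ and $y\in V_2$ by $(G_2(y,t_i))_i$. Let $d_S$ be the normalized Hamming distance between labels.

\begin{algorithm}[h]
\caption{Testing isomorphism.}\label{alg:test}
\begin{algorithmic}[1]
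\STATE Query $\ell$ independent uniform columns of each graph. Let $\hat d$ be the resulting estimate of $d$.
\STATE On each side, find weights $u>0$ such that $E(x,x')=u(x)u(x')e^{-D\hat d(x,x')}$ has all row sums equal to $1$. Define $K_S(x,y)=e^{-\eta}u(x)u(y)e^{-Dd_S(x,y)}$ on $V_1\sqcup V_2$.
\STATE Form a pool by keeping every vertex with probability $\sqrt{2\ell/n}$. Run $N$ independent pairs of trials of rate $\gamma=\eta$. A pair of trials \emph{conflicts} if they return $(x,y)$ and $(z,w)$ with $G_1(x,z)\ne G_2(y,w)$.
\STATE Accept if and only if, for some $S$ with vertices in the pool, no trial alarms, the first trial returns in at least $\eta(1-6\eta)N$ pairs, and at most $\eta^2\epsilon N/10$ pairs conflict.
\end{algorithmic}
\end{algorithm}

The weights exist (Appendix~\ref{app:support}), and $u\le1$ because $u(x)^2=E(x,x)\le1$. The matrix $e^{-Dd_S}$ is the entrywise product over $i\le\ell$ of the positive semidefinite matrices $e^{-D/\ell}+(1-e^{-D/\ell})\mathbf 1\{\text{the labels agree at }i\}$. So $K_S$ is a kernel with envelope $E$.

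\subsection{Intuition}

Suppose that half of the vertices form classes of $n^{1/3}$ twins, while the other half have unrelated rows. Given correct seeds, two samples of size $\sqrt n$ contain about $n^{1/3}$ matching pairs from the large classes, and only $O(1)$ from the rest. A raw count says nothing about the second half. Dividing by the class size fixes this. Every vertex then contributes equally, and a trial returns a pair with probability about $\gamma$ only if almost every vertex has a partner.

Wrong seeds could imitate this rate by giving many dissimilar vertices the same label. By the Cauchy--Schwarz inequality, this must also happen within one of the graphs. It then triggers alarms at a comparable rate, so the same small samples detect it.

\section{Main Results}

\begin{theorem}\label{thm:match}
Fix $\epsilon\in(0,1)$ and an integer $k\ge1000$. For all sufficiently large $n$ and all graphs $G_1,G_2$, the following holds w.h.p. Algorithm~\ref{alg:main} makes at most $n^{1+400/k}$ queries, outputs a bijection $\hat\pi$ with $\err(\hat\pi)\le\dist+\epsilon$, and outputs a number within $\epsilon$ of $\dist$.
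\end{theorem}

\begin{theorem}\label{thm:test}
For all sufficiently large $n$ and all $\epsilon\in(0,1)$, there is a non-adaptive algorithm with $O(\epsilon^{-23}n\log^{11/2}n)$ queries that accepts with probability at least $2/3$ if $\dist=0$, and rejects with probability at least $2/3$ if $\dist\ge\epsilon$.
\end{theorem}

Fischer and Matsliah \cite{FM} proved that, for a sufficiently small constant $\epsilon>0$, every adaptive algorithm for the task in Theorem~\ref{thm:test} needs $\Omega(n)$ queries. Letting $k$ grow slowly with $n$ in Theorem~\ref{thm:match} therefore gives the following.

\begin{corollary}
Let $0\le\epsilon_1<\epsilon_2$ be constants, with $\epsilon_2$ sufficiently small. For two unknown graphs, the query complexity of distinguishing $\dist\le\epsilon_1$ from $\dist\ge\epsilon_2$ is $n^{1+o(1)}$. When $\epsilon_1=0$, it is $\tilde\Theta(n)$.
\end{corollary}

\section{Analysis}

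We state the lemmas and deduce the two theorems here. The query counts are in Appendix~\ref{app:queries}, and the lemmas are proved in Appendix~\ref{app:proofs}. In the analysis of Algorithms~\ref{alg:weak} and~\ref{alg:main}, $\epsilon$ and $k$ are fixed. Hence $\Lambda$ eventually exceeds every constant and every power of $\log n$.

\subsection{Control Wrong Seeds}

The first lemma holds for every kernel, whichever seeds produced it. For a function $\varphi$ on one side, we keep the normalization $\|\varphi\|^2=\frac1n\sum_x\varphi(x)^2$.

\begin{lemma}\label{lem:trial}
Consider a trial of rate $\gamma$.
\begin{enumerate}
\item[(i)] If there are no bad pairs, then $\|\omega/n\|_1\le1$ and $\|\nu-\omega/n\|_1\le3\gamma$.
\item[(ii)] If the alarm probability is at most $\eta\gamma$, where $\eta\le1/2$, then for all $\varphi:V_1\to[0,1]$ and $\psi:V_2\to[0,1]$,
\[
\sum_{x,y}\varphi(x)\psi(y)\nu(x,y)\le\sqrt{(\|\varphi\|^2+12\eta)(\|\psi\|^2+12\eta)}+24\eta .
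\]
\end{enumerate}
\end{lemma}

\subsection{Find a Slice That Retains the Correlation}

\begin{lemma}\label{lem:slice}
Suppose that $\val_{A,B}(\pi,\tau)\ge\epsilon$, where $\pi$ is a bijection and $\rc\tau\le1$. Then w.h.p.\ $\Slice(A,B,\epsilon)$ outputs a slice for which there is a matrix $\sigma$ with $\rc\sigma\le1$ and the following properties.
\begin{enumerate}
\item[(a)] $\val_{\alpha A,\beta B}(\sigma,\tau)\ge\epsilon'$.
\item[(b)] If $S$ consists of $m$ independent $\tau$-seeds, then w.h.p.\ $K_S$ has no bad pairs and $|\sigma|\le\Lambda^4\omega_S$ entrywise.
\end{enumerate}
\end{lemma}

Part (b) says that the marked pairs include a non-negligible share of useful pairs. Applying the lemma to rows and to columns gives a weak matcher.

\begin{lemma}\label{lem:weak}
If $\val_{A,B}(\pi,\pi)\ge\epsilon$ for some bijection $\pi$, then w.h.p.\ some output $(\sigma,\tau)$ of Algorithm~\ref{alg:weak} satisfies $|\val_{A,B}(\sigma,\tau)|\ge\Lambda^{-99}$.
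\end{lemma}

\subsection{Proof of Theorem~\ref{thm:match}}

Let $X^*$ be the Gram matrix of the $\pm1$ entries of $G_1$ and $G_2$. It is a predictor, and $\val_{X^*}=\val_{G_1,G_2}$. In round $t$ we have $\val_{A,B}=(\val_{X^*}-\val_{X_t})/2$.

Each round uses fresh randomness. By Hoeffding's inequality and a union bound, w.h.p.\ every estimate is accurate to within $\xi$, and the conclusion of Lemma~\ref{lem:weak} holds in every round in which its hypothesis does. We work on this event. Then $X^*\in\mathcal C_t$ for all $t$.

Write $\rho_t=X_t/(2n^2)$, and let $\mathsf H$ denote entropy. The sets $\mathcal C_t$ are convex and decreasing, so $(X_t+X_{t+1})/2\in\mathcal C_t$. The maximality of $X_t$ and inequality~\eqref{eq:pinsker} give
\[
\mathsf H(\rho_t)-\mathsf H(\rho_{t+1})\ge\tfrac14\|\rho_t-\rho_{t+1}\|_{\rm tr}^2,
\]
where $\|\cdot\|_{\rm tr}$ is the trace norm. (For the last round, define $X_{t+1}$ by the same rule.) Entropy lies in $[0,\ln(2n^2)]$, and $\Lambda^{201}>4\xi^{-2}\ln(2n^2)$. Hence some round $t$ has $\|\rho_t-\rho_{t+1}\|_{\rm tr}\le\xi$.

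For $\rc\sigma,\rc\tau\le1$, we have $\val_X(\sigma,\tau)=\operatorname{tr}(O\rho)$, where $O$ is the symmetric matrix with zero diagonal blocks and off-diagonal block $\sigma\otimes\tau$. Its spectral norm is at most $1$. So every pair measured in round $t$ satisfies
\[
|\val_{X_t}-\val_{X^*}|\le|\val_{X_t}-\val_{X_{t+1}}|+|\val_{X_{t+1}}-\val_{X^*}|\le3\xi .
\]
Since $3\xi/2<\Lambda^{-99}$, the hypothesis of Lemma~\ref{lem:weak}, with parameter $\epsilon/4$, fails in this round. In particular, an optimal bijection $\pi^*$ has $\val_{X^*}(\pi^*,\pi^*)<\val_{X_t}(\pi^*,\pi^*)+\epsilon/2$. Therefore
\[
\val_{X^*}(\pi_t,\pi_t)\ge\val_{X_t}(\pi_t,\pi_t)-3\xi\ge\val_{X_t}(\pi^*,\pi^*)-3\xi\ge\val_{X^*}(\pi^*,\pi^*)-\epsilon/2-3\xi .
\]
Selecting the largest estimate loses at most $2\xi$ more. Thus $\err(\hat\pi)\le\dist+\epsilon/4+5\xi/2$, and the reported number is within $\xi/2$ of $\err(\hat\pi)$. \qed

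\subsection{Proof of Theorem~\ref{thm:test}}

A \emph{coupling} is a probability distribution on $V_1\times V_2$ with uniform marginals. For a nonnegative matrix $\kappa$, let
\[
\err(\kappa)=\sum_{x,y,z,w}\kappa(x,y)\kappa(z,w)\mathbf 1\{G_1(x,z)\ne G_2(y,w)\}.
\]
A pair of trials conflicts with probability $\eta^2\err(\nu)$. All implicit constants in this subsection are absolute.

\begin{lemma}\label{lem:couple}
If the alarm probability is at most $\eta\gamma$ and $\|\nu\|_1\ge1-7\eta$, then $\|\nu-\kappa\|_1=O(\sqrt\eta)$ for some coupling $\kappa$.
\end{lemma}

\begin{lemma}\label{lem:round}
Every coupling $\kappa$ satisfies $\dist\le3\,\err(\kappa)$.
\end{lemma}

By Hoeffding's inequality, with probability $1-o(1)$ we have $|\hat d-d|\le\delta$ on all same-side pairs. Condition on the columns queried in line 1. There are $n^{2\ell}$ sequences $S$. With probability at least $1-6n^{2\ell}e^{-2N\eta^6}=1-o(1)$, for every $S$ the frequencies of alarms and returns in the first trial, and of conflicts, are within $\eta^3$ of their probabilities. Assume both events.

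\emph{Soundness.} Suppose that some $S$ leads to acceptance. Its alarm probability is at most $\eta^3\le\eta\gamma$. Also $\|\nu\|_1\ge1-7\eta$ and $\err(\nu)\le\epsilon/10+\eta$. Lemma~\ref{lem:couple} gives a coupling with $\err(\kappa)\le\epsilon/10+O(\sqrt\eta)<\epsilon/3$, if $c_0$ is small. By Lemma~\ref{lem:round}, $\dist<\epsilon$.

\emph{Completeness.} Suppose that the graphs are isomorphic, and identify $V_1$ with $V_2$ through an isomorphism. Write $u_1,u_2$ for the weights on the two sides. The number of vertices that lie in the pool on both sides is binomial with mean $2\ell$. With probability $1-o(1)$ it is at least $\ell$. Let $S$ consist of $\ell$ of them chosen at random. This is a uniform sample without replacement, so with probability $1-o(1)$ we have $|d_S-d|\le\delta$ on all pairs.

It follows that $e^{-Dd_S}$ is within a factor $e^{\eta}$ of $e^{-D\hat d}$, for the estimate $\hat d$ of either graph. Hence there are no bad pairs. Using the row sums of $E$ on each side in turn,
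\[
\|\omega\|_1\ge e^{-2\eta}\max\Big\{\sum_x\frac{u_2(x)}{u_1(x)},\ \sum_x\frac{u_1(x)}{u_2(x)}\Big\}\ge e^{-2\eta}n,
\]
where the last step uses $r+1/r\ge2$. By Lemma~\ref{lem:trial}(i), $\|\nu\|_1\ge1-5\eta$. So the first two conditions of line 4 hold.

Let $\kappa$ be the coupling from Lemma~\ref{lem:couple}. If $d(x,y)>2\eta$, then $\omega(x,y)\le e^{-D\eta}=n^{-2}$. Since $\nu\le\omega/n$, such pairs have total $\nu$-mass at most $1/n\le\eta$. Thus $\E_\kappa d(x,y)=O(\sqrt\eta)$. Now compare $G_1(x,z)$ with $G_1(y,z)$, and then $G_1(y,z)$ with $G_1(y,w)$. The marginals of $\kappa$ are uniform, so $\err(\kappa)\le2\E_\kappa d(x,y)$. Hence $\err(\nu)=O(\sqrt\eta)$, and the third condition holds when $c_0$ is small. \qed

\section{Conclusion}

We have shown that two arbitrary unknown graphs can be matched, up to an additive error of $\epsilon n^2$, from $n^{1+o(1)}$ queries, and that isomorphism testing has query complexity $\tilde\Theta(n)$. In both results, as in \cite{YXL}, deep witnesses make a few seeds sufficient once degrees are controlled. The constants in Theorem~\ref{thm:match} grow like a tower in $k$, and its algorithm is adaptive. We do not know whether $\tilde O(n)$ queries, or non-adaptive queries, suffice for that theorem. The correct power of $\log n$ in Theorem~\ref{thm:test} also remains open.

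\appendix

\section{Query Complexity Analysis}\label{app:queries}

\emph{Algorithm~\ref{alg:weak}.} The matrices $\alpha,\beta,\alpha',\beta'$ have at most $m$ nonzero entries per row. So an entry of any transformed array costs at most $m^2$ entries of $A$ or $B$. Line 1 reads polylogarithmically many rows and columns.

W.h.p.\ every trial samples at most $\sqrt n$ vertices on each side, and the pool has at most $2m\sqrt n\ln n$ vertices on each side. To evaluate a quadruple for \emph{all} candidates, it suffices to read the entries between its samples and the pool, and the entries between its samples. This costs $n\,\mathrm{polylog}\,n$ queries. Line 4, and each repetition of line 5, also cost $n\,\mathrm{polylog}\,n$ queries. The number of pairs of slices is bounded. So there are at most $n\Lambda^{182}$ queries and at most $\Lambda^{101}$ outputs.

\emph{Algorithm~\ref{alg:main}.} An entry of $A$ or $B$ costs one adjacency query. A round costs at most $n\Lambda^{182}+O(\Lambda^{302})\le n\Lambda^{183}$ queries. The total is at most $n\Lambda^{384}\le n^{1+400/k}$.

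\emph{Algorithm~\ref{alg:test}.} We query the columns of line 1, all entries between the trial samples and the pool, and all entries between the two samples of each pair of trials. These positions do not depend on any answer. Their expected number is
\[
O\big(\ell n+N\sqrt{\eta n}\sqrt{\ell n}+N\eta n\big)=O\big(\eta^{-23/2}\,n\log^{11/2}n\big),
\]
since $\ell=O(\eta^{-4}\log^3n)$ and $N=O(\eta^{-10}\log^4n)$. Aborting at ten times the expectation adds at most $1/10$ to the error probability. If $2\ell>n$, the stated bound is $\Omega(n^2)$, which covers reading both graphs.

\section{Postponed Proofs}\label{app:proofs}

\subsection{Supporting Theorems}\label{app:support}

\emph{Concentration} \cite{Hoe,McD}. The average of $m$ independent variables in an interval of length $b$ deviates from its mean by more than $t$ with probability at most $2e^{-2mt^2/b^2}$. The same holds for sampling without replacement. The average of $m$ independent vectors of norm at most $1$ is farther than $m^{-1/2}+t$ from its mean with probability at most $e^{-mt^2/2}$. This follows from the bounded differences inequality. With $m=\lceil\ln^2n\rceil$ and $t=(\ln n)^{-1/4}$, any polynomial number of bounded averages are simultaneously accurate to $o(1)$ w.h.p.

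\emph{Birkhoff--von Neumann.} Every doubly stochastic matrix is a mixture of permutation matrices. If $\rc M\le1$, then $|M|\le Q$ entrywise for some doubly stochastic $Q$. Draw a permutation with mean $Q$, and give its entry $(x,y)$ a random sign with mean $M(x,y)/Q(x,y)$. The resulting signed permutation matrix has mean $M$.

\emph{Scaling} \cite{Sink}. Let $Q$ be a symmetric nonnegative matrix with unit diagonal. The function $\frac12\sum_{x,x'}Q(x,x')e^{r_x+r_{x'}}-\sum_xr_x$ is coercive. At a minimizer, $u=e^r$ satisfies $u(x)\sum_{x'}Q(x,x')u(x')=1$ for all $x$.

\emph{Entropy.} For positive semidefinite matrices $\rho,\rho'$ of trace one, the quantum Pinsker inequality \cite{Wat} states that $\operatorname{tr}\rho(\ln\rho-\ln\rho')\ge\frac12\|\rho-\rho'\|_{\rm tr}^2$. Applying it to each matrix and their midpoint gives
\begin{equation}\label{eq:pinsker}
\mathsf H\Big(\frac{\rho+\rho'}2\Big)\ge\frac{\mathsf H(\rho)+\mathsf H(\rho')}2+\frac18\|\rho-\rho'\|_{\rm tr}^2 .
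\end{equation}

\subsection{Proof of Lemma~\ref{lem:trial}}

A returned pair must be sampled and marked. Hence
\begin{equation}\label{eq:nu}
\nu\le\omega/n,\qquad\text{and every row and column of $\nu$ has sum at most }p/\gamma .
\end{equation}

(i) The two diagonal blocks of $K$ are nonnegative and dominated by $E$, so their spectral norms are at most $1$. Since $K$ is positive semidefinite, $\omega$ also has spectral norm at most $1$. Thus $\|\omega\|_1\le n$. Likewise, the squares of the row sums of $\omega$ add up to at most $n$, and so do the squares of its column sums.

Let $Z$ be the number of marked pairs. Two distinct pairs are either disjoint or share one vertex. Therefore
\[
\gamma\|\omega/n-\nu\|_1=\E Z-\Prob\{Z=1\}\le\E[Z(Z-1)]\le p^4n^2+2p^3n=\gamma^2+2\gamma p\le3\gamma^2,
\]
where we used $p\le\gamma$.

(ii) Consider the graph of bad pairs on one side. Take an edge-maximal subgraph $\Gamma$ with maximum degree at most $\lceil1/p\rceil$, and let $q$ be its number of edges. The number $Y$ of its sampled edges has mean $\lambda=p^2q$. Also
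\[
\E Y^2\le\lambda+\lambda^2+2q(\lceil1/p\rceil-1)p^3\le3\lambda+\lambda^2 .
\]
Hence $\eta\gamma\ge\Prob\{Y>0\}\ge\lambda/(3+\lambda)$. This gives $\lambda\le6\eta\gamma$, that is, $q\le6\eta n$.

Let $J$ be the set of vertices of degree $\lceil1/p\rceil$ in $\Gamma$. Then $|J|\le2qp$. By \eqref{eq:nu}, the pairs meeting $J$ have $\nu$-mass at most $2qp^2/\gamma\le12\eta$.

By maximality, every bad pair disjoint from $J$ belongs to $\Gamma$. Let $\tilde\varphi$ be $\varphi$ with its values on $J$ set to zero. Then
\[
\tilde\varphi^\top K\tilde\varphi\le\tilde\varphi^\top E\tilde\varphi+2q\le n(\|\varphi\|^2+12\eta).
\]
Define $\tilde\psi$ in the same way on the other side. By \eqref{eq:nu} and the Cauchy--Schwarz inequality for $K$,
\[
\sum_{x,y}\varphi(x)\psi(y)\nu(x,y)\le\frac{\tilde\varphi^\top\omega\tilde\psi}n+24\eta\le\frac{\sqrt{(\tilde\varphi^\top K\tilde\varphi)(\tilde\psi^\top K\tilde\psi)}}n+24\eta .
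\]
The claim follows. \qed

\subsection{Proof of Lemma~\ref{lem:slice}}

Let $(s,t,\chi)$ be a $\tau$-seed. Regard $a_x=A(x,s)$ and $b_y=\chi B(y,t)$ as vectors in one $L^2$ space. They have norm at most $1$, and
\[
\val_{A,B}(\sigma,\tau)=\frac1n\sum_{x,y}\sigma(x,y)\ip{a_x}{b_y}.
\]
Since $s$ and $t$ are uniform, w.h.p.\ all same-side inner products of $a,b$ are within $o(1)$ of those of $\hat a,\hat b$.

Every family formed in (S2)--(S4) is $M\hat a$ or $M\hat b$ for a matrix with $\rc M\le L$. Its \emph{true version} is $Ma$ or $Mb$. The two versions have the same vector norms, same-side inner products and seminorms $\|\cdot\|_{(h)}$, up to $o(1)$. Whenever we take an inner product across the two sides, we use true versions. Define
\[
\Phi(r,r')=\frac1n\sum_x|\ip{r_x}{r'_{\pi x}}| .
\]
This is subadditive in each argument, and $\Phi(a,b)\ge\epsilon$.

\emph{Step 1: one piece is correlated with $b$.}
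Since $h_k=1$, the final remainder in (S2) has norm at most $\epsilon/4$. Level $j$ has at most $\theta_j^{-2}$ pieces, and $\sum_j\theta_j^{-2}\epsilon_j=\epsilon/2$. So some piece $g$, of some level $j$, has $\Phi(g,b)\ge\epsilon_j$. We follow the slice built from this piece.

Suppose that $j\ge2$. The piece arises from the remainder of level $j-1$ by applying one averaging and fewer than $\theta_j^{-2}$ matrices of the form $\mathrm{Id}-P$. By \eqref{eq:mono},
\begin{equation}\label{eq:light}
\|g\|_{(h_{j-1})}\le2^{\theta_j^{-2}}\theta_{j-1}=\epsilon_j(\theta_j')^2/8 .
\end{equation}
By \eqref{eq:mono} again, setting vectors to zero preserves this bound.

\emph{Step 2: (S3) retains the correlation.}
There are three losses, and each is at most $\epsilon_j/8+o(1)$.

First, since $\|g\|\le1$, the vectors of $g$ with norm above $8/\epsilon_j$ contribute at most $\epsilon_j/8+o(1)$ to $\Phi(g,b)$. We remove them.

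Second, suppose that $j\ge2$, and let $Pr$ be a piece peeled from $b$. For a suitable signed permutation matrix $\Pi$,
\[
\Phi(g,Pr)=\frac1n\sum_y\ip{(P\Pi g)_y}{r_y}\le\|g\|_{(h_{j-1})}\|r\| .
\]
There are at most $(\theta'_j)^{-2}$ such pieces, and $\|r\|\le1+o(1)$. By \eqref{eq:light}, replacing $b$ by $g'$ loses at most $\epsilon_j/8+o(1)$.

Third, since $\|g'\|\le1$, removing its vectors of norm above $64/\epsilon_j^2$ loses at most $(8/\epsilon_j)(\epsilon_j^2/64)+o(1)$.

Thus $\Phi(g,g')\ge\epsilon_j/2$ before scaling, and $\Phi(g,g')\ge\epsilon_j^5/2^{15}=4c$ after it. Call $x$ \emph{good} if $|\ip{g_x}{g'_{\pi x}}|\ge3c$. Each term of $\Phi$ is at most $1/4+o(1)$, so at least $3cn$ vertices are good.

\emph{Step 3: (S4) removes few vertices.}
Let $j\ge2$. Before (S4), both families have seminorm $\|\cdot\|_{(h_{j-1})}$ at most $\theta_j'$. The sets removed on one side are disjoint and have size at least $h_{j-1}$. In each of them, all vectors have inner product at least $c^k/2$ in absolute value with one vector of norm at most $1/2$. So with suitable signs, their average has norm at least $c^k$. Using these sets as cells shows that they cover at most a $(\theta'_j/c^k)^2=c^2/4$ fraction of the side. At least $2cn$ good vertices remain.

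\emph{Step 4: the matrix $\sigma$.}
Within each cell of the averaging that produced $g$, the vectors $g_x$ are equal up to sign, in both versions. Steps (S3) and (S4) therefore remove whole cells. Every good vertex lies in a cell, because $g$ vanishes elsewhere.

For each good $x$ in a cell $I$ and each $x'\in I$, set
\[
\sigma(x',\pi x)=\frac{\operatorname{sign}\ip{g_{x'}}{g'_{\pi x}}}{|I|}.
\]
Set all other entries to zero. Then $\rc\sigma\le1$, $|\sigma|\le1/h$ and $\|\sigma\|_1\ge2cn$. On the support of $\sigma$, the inner products have absolute value at least $3c$.

By vector concentration, w.h.p.\ every vector of $L\alpha a$ and $L\beta b$ is within $o(1)$ of the corresponding true vector of $g$ and $g'$. Hence
\[
\val_{\alpha A,\beta B}(\sigma,\tau)\ge2c(3c-o(1))/L^2\ge\epsilon',
\]
which is (a).

\emph{Step 5: the kernel.}
Let $S$ consist of $m$ independent $\tau$-seeds. W.h.p.\ all inner products of the vectors $F$ are within $o(1)$ of those of the true vectors of $g$ and $g'$. In particular, no vector is shrunk in (S6).

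A same-side pair outside $\mathcal N$ has $|\ip{F_x}{F_{x'}}|\le c^k$, and hence $\ip{F_x}{F_{x'}}^D\le n^{-2}$. So it is not bad. A pair in $\mathcal N$ is never bad.

On the support of $\sigma$ we have $|\ip{F_x}{F_y}|\ge c$. The minimality of $D$ gives $c^D\ge c^2\Lambda^{-2}$. Therefore, on this support,
\[
\omega_S\ge\frac{c^2}{3h\Lambda^3}\ge\frac1{h\Lambda^4}\ge\frac{|\sigma|}{\Lambda^4},
\]
which is (b). \qed

\subsection{Proof of Lemma~\ref{lem:weak}}

Apply Lemma~\ref{lem:slice} with column matrix $\pi$. This gives a slice and a matrix $\sigma$. Apply it again to the transposed arrays $(\alpha A)^\top,(\beta B)^\top$, with bijection $\pi$ and column matrix $\sigma$. This gives a second slice and a matrix $\tau$ with
\begin{equation}\label{eq:corr}
n^{-2}\sum_{e,f}\sigma(e)\tau(f)R(e,f)\ge\epsilon'',
\end{equation}
where $\epsilon''>0$ depends only on $\epsilon$ and $k$. We consider lines 2--5 for this pair of slices.

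For nonnegative matrices $\mu,\mu'$, define
\[
\cyc(\mu,\mu')=\sum_{e,e',f,f'}\mu(e)\mu(e')\mu'(f)\mu'(f')\,R(e,f)R(e,f')R(e',f)R(e',f').
\]
It equals $\sum_{e,e'}\mu(e)\mu(e')\big(\sum_f\mu'(f)R(e,f)R(e',f)\big)^2$. So it is increasing in $\mu$, and by symmetry in $\mu'$. On matrices of mass at most $2$, it is $16$-Lipschitz in each argument for $\|\cdot\|_1$. It is also the sum of the fourth powers of the singular values of $R$, viewed as an operator from $L^2(\mu')$ to $L^2(\mu)$. Since $|\sigma|/n$ and $|\tau|/n$ have mass at most $1$, \eqref{eq:corr} implies $\cyc(|\sigma|/n,|\tau|/n)\ge(\epsilon'')^4$.

\emph{The pool contains a good candidate.}
For the $i$-th sample of the pool, draw an independent signed permutation matrix with mean $\sigma$. Except with probability $e^{-\ln^2n}$, the sample contains both endpoints of one of its nonzero entries. A uniform choice among such entries is a $\sigma$-seed. Thus, outside an event of probability $n^{-\omega(1)}$, the pool contains $m$ independent $\sigma$-seeds $S'$. In the same way it contains $m$ independent $\pi$-seeds $S$.

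By Lemma~\ref{lem:slice}(b), w.h.p.\ neither $K_S$ nor $K'_{S'}$ has a bad pair, and
\[
\cyc(\omega_S/n,\omega'_{S'}/n)\ge\Lambda^{-16}(\epsilon'')^4\ge\Lambda^{-17}.
\]
Lemma~\ref{lem:trial}(i) then gives $\cyc(\nu,\nu')\ge\Lambda^{-17}-96\gamma\ge3\Lambda^{-18}$.

\emph{Some candidate passes.}
For any candidate, the expected score is $\gamma^4\cyc(\nu,\nu')$. There are at most $(2n^2)^{2m}=e^{O(\log^3n)}$ candidates, and the trials are independent of the pool. By Hoeffding's inequality, w.h.p.\ all average scores and all alarm frequencies are within $\Lambda^{-90}=\gamma^4\Lambda^{-18}$ of their means. So the good candidate passes. Moreover, every candidate that passes has $\cyc(\nu,\nu')\ge\Lambda^{-18}$, and both of its alarm probabilities are at most $\Lambda^{-90}\le\eta\gamma$.

\emph{Every candidate that passes is useful.}
Lemma~\ref{lem:trial}(ii) with $\varphi=\psi=1$ gives $\|\nu\|_1\le2$. So the set $I$ of rows with sum above $1/(\eta n)$ has size at most $2\eta n$. The same lemma with $\varphi=\mathbf 1_I$ and $\psi=1$ shows that these rows have mass $O(\sqrt\eta)=O(\Lambda^{-20})$. The same holds for columns, and for $\nu'$. Hence $\cyc(\mu,\mu')\ge\Lambda^{-18}/2$.

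Let $Y(e',f')$ be the value of $\val_{A,B}$ on the pair output in line 5. Then $|Y|\le1$ and
\[
Y(e',f')=n^{-2}\sum_{e,f}\sigma_{f'}(e)\tau_{e'}(f)R(e,f).
\]
Consequently
\[
\sum_{e',f'}\mu(e')\mu'(f')R(e',f')Y(e',f')=\eta^2\cyc(\mu,\mu')\ge\Lambda^{-98}/2 .
\]
Both $\mu$ and $\mu'$ have mass at most $2$, so one draw has $\E|Y|\ge\Lambda^{-98}/8\ge2\Lambda^{-99}$. Thus $\Prob\{|Y|\ge\Lambda^{-99}\}\ge\Lambda^{-99}$. All $\Lambda^{100}$ draws fail with probability at most $e^{-\Lambda}$. \qed

\subsection{Proof of Lemma~\ref{lem:couple}}

Let $I\subseteq V_1$ and $t=\sqrt\eta$. Apply Lemma~\ref{lem:trial}(ii) with $\varphi=(1+t\mathbf 1_I)/2$ and $\psi=1/2$, and bound the geometric mean by the arithmetic mean. This gives
\[
\|\nu\|_1+t\,\nu(I\times V_2)\le1+t|I|/n+t^2/2+144\eta .
\]
Since $\|\nu\|_1\ge1-7\eta$, we get $\nu(I\times V_2)\le|I|/n+152\sqrt\eta$.

Take $I$ to be the set of rows with sum above $1/n$. Scaling these rows down to sum $1/n$ removes mass $O(\sqrt\eta)$. Do the same for the columns. The result has all marginals at most $1/n$ and mass $1-O(\sqrt\eta)$. Adding the normalized product of the marginal deficits completes it to a coupling. \qed

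\subsection{Proof of Lemma~\ref{lem:round}}

Let $\pi_1,\pi_2,\pi_3$ be independent random bijections with mean $n\kappa$. Put $M_{ij}(x,z)=G_2(\pi_ix,\pi_jz)$, and let $\Delta$ be the normalized Hamming distance between matrices. For $i\ne j$, independence gives $\E\Delta(G_1,M_{ij})=\err(\kappa)$.

Both $\Delta(M_{11},M_{21})$ and $\Delta(M_{13},M_{23})$ equal the average over $x$ of the distance between rows $\pi_1x$ and $\pi_2x$ of $G_2$. Therefore
\[
\err(\pi_1)=\Delta(G_1,M_{11})\le\Delta(G_1,M_{21})+\Delta(G_1,M_{13})+\Delta(G_1,M_{23}).
\]
Taking expectations finishes the proof. \qed

\end{document}
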